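\documentclass[12pt,a4paper]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CB}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SB}{\mathbb{S}}
\newcommand{\PB}{\mathbb{P}}
\newcommand{\AB}{\mathbb{A}}
\newcommand{\LB}{\mathbb{L}}
\newcommand{\RC}{\mathcal{R}}
\newcommand{\FC}{\mathcal{F}}
\newcommand{\MC}{\mathcal{M}}
\newcommand{\WC}{\mathcal{W}}
\newcommand{\Cinfty}{\mathcal{C}^{\infty}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\MR}{\mathrm{M}\mathbb{R}}
\newcommand{\ON}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Sym}{\operatorname{Sym}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
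\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{case}{Case}
\numberwithin{equation}{section}

\title{On approximation of maps from spheres\\ into homogeneous spaces of classical type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Y$ be a homogeneous space for a linear real algebraic group $G$, with isotropy group $H$. Bochnak and Kucharz conjectured that every $\Cinfty$ map from the unit sphere $\SB^n$ into $Y$ is a $\Cinfty$ limit of regular maps. We prove this for all $n$, provided that the maximal compact subgroups of $G$ and $H$ have no simple factor of type $F_4$, $E_6$, $E_7$ or $E_8$. The embedding of $H$ in $G$ is arbitrary, and no rationality property of $Y$ is assumed. Spheres, Stiefel manifolds, classical groups and classical symmetric spaces are special cases.
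\end{abstract}

\noindent\textbf{Key words and phrases.} Regular map, approximation, homogeneous space, torsor, quadratic form, Real cobordism.

\noindent\textbf{Mathematics subject classification (2020).} 14P05, 14P25, 14F42, 11E81.

\section{Introduction}

The subject of this paper is the existence of regular maps in a prescribed homotopy class of maps defined on the unit sphere $\SB^n\subset\R^{n+1}$. Real algebraic varieties, regular maps, linear real algebraic groups and their homogeneous spaces are understood as in \cite{BCR,BK}. We write $\RC(X,Y)$ for the set of regular maps from $X$ into $Y$.

Let $Y$ be a homogeneous space for a linear real algebraic group. Bochnak and Kucharz proved that a $\Cinfty$ map from a nonsingular real algebraic variety into $Y$ is a $\Cinfty$ limit of regular maps as soon as it is homotopic to a regular map \cite[Theorem~1.1]{BK}. Their theorem does not say which homotopy classes contain regular maps. The first conjecture of their paper asserts that all of them do when the domain is a unit sphere, so that $\RC(\SB^n,Y)$ is dense in $\Cinfty(\SB^n,Y)$.

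We say that a linear real algebraic group is \emph{of classical type} if the Lie algebra of a maximal compact subgroup has no simple ideal of type $F_4$, $E_6$, $E_7$ or $E_8$. Thus type $G_2$ is allowed, and the group need not be compact, connected or reductive. We establish the conjecture for these groups.

\begin{theorem}\label{main}
Let $Y$ be a homogeneous space for a linear real algebraic group $G$, and let $H$ be the isotropy group of a point of $Y$. Assume that $G$ and $H$ are of classical type. Then $\RC(\SB^n,Y)$ is dense in $\Cinfty(\SB^n,Y)$ for every $n\ge1$. In particular, every continuous map from $\SB^n$ into $Y$ is homotopic to a regular map.
\end{theorem}

The targets singled out in \cite[Sections 5 and 6]{BK} are all covered.

\begin{corollary}\label{cor}
Let $Y$ be a unit sphere $\SB^p$, a real, complex or quaternionic Stiefel manifold, or one of the groups $\ON(m)$, $\SO(m)$, $\Spin(m)$, $\U(m)$, $\SU(m)$, $\Sp(m)$. Then $\RC(\SB^n,Y)$ is dense in $\Cinfty(\SB^n,Y)$ for every $n\ge1$.\qed
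\end{corollary}

The theorem reaches much further, since it places no condition on the embedding of $H$.

\begin{example}\label{ex}
The conclusion of Theorem~\ref{main} holds for the following varieties.
\begin{enumerate}[label=(\roman*)]
\item The classical compact symmetric spaces, such as $\SU(m)/\SO(m)$, $\SU(2m)/\Sp(m)$ and the oriented Grassmannians.
\item The quotients of a compact classical group by a torus or by a finite subgroup.
\item The quotients $\SO(N)/\varrho(L)$, $\SU(N)/\varrho(L)$ and $\Sp(N)/\varrho(L)$, where $L$ is any product of unitary, spin and symplectic groups and $\varrho$ is any representation of $L$ in the group in question.
\end{enumerate}
\end{example}

The conjecture is known for $n=1$ by Benoist and Wittenberg \cite[Theorem~A]{BW}, and for Grassmannians, hence for $\SB^1$, $\SB^2$ and $\SB^4$, by \cite{BK87}. For maps $\SB^n\to\SB^p$ it is proved in \cite[Theorem~5.6]{BK} when $n-p\le3$ and in some further cases, building on work that includes \cite{Wo,PT}. For classical groups and Stiefel manifolds it is proved in \cite[Section~6]{BK} in certain ranges of dimensions. Banecki showed that the classes of regular maps form a subgroup of $\pi_n(Y)$ when $Y$ is a sphere \cite{Ba1} or, more generally, nonsingular and retract rational \cite{Ba4}. Our method does not settle the conjecture in the presence of the four excluded types.

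The proof has two parts. In Sections \ref{s2} and \ref{s3} we approximate continuous sections of Zariski locally trivial sphere bundles over $\SB^n$ by regular maps. This uses Real cobordism, and it depends on the rationality of the total space. Rationality is not available for the spaces in Example~\ref{ex}. In Sections \ref{s4}--\ref{s6} we therefore view a map into $G/H$ as an $H$-torsor together with a trivialization of the induced $G$-torsor. We construct torsors with both a prescribed topological type and a controlled generic fiber. The delicate dimensions $n$ are the powers of $2$.

The first part rests on the description of algebraic cobordism by Hilbert schemes due to Elmanto, Hoyois, Khan, Sosnilo and Yakerson \cite{E1}, and on a theorem of Koll\'ar and Voisin \cite{KV}. For the general program of comparing algebraic and continuous maps through motivic homotopy theory, see \cite{ABH}. Lemma~\ref{retract} uses Gromov's localization trick \cite[3.5]{Gr}. The connection between Rost motives and Real cobordism goes back to Hu and Kriz \cite{HK2}, and algebraic bundles on spheres were obtained from Clifford modules by Fossum \cite{Fo}.

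\section{Maps from unit spheres into rational varieties}\label{s2}

From now on $n\ge2$, unless stated otherwise. In this section and the next, a variety is a quasiprojective scheme over $\R$; its set of real points is a real algebraic variety. We denote by $Q\subset\PB^{n+1}$ the projective closure of the affine quadric $x_0^2+\dots+x_n^2=1$. Thus $Q(\R)=\SB^n$.

\begin{notation}\label{not2}
Let $C_2$ be the group of order $2$ and $\rho$ its real regular representation. Taking complex points defines a functor $\Rea$ from motivic spectra over $\R$ to genuine $C_2$-spectra \cite{HO}. It sends $T=(\PB^1,\infty)$ to $S^\rho$ and $\MGL$ to the Real cobordism spectrum $\MR$. For $V$ smooth, put $M(V)=\MGL\wedge V_+$.

Let $\Omega$ be algebraic cobordism and $\LB$ the Lazard ring, so that $\Omega/\LB_{>0}\Omega$ is the Chow group \cite{LM}. For $X,V$ smooth and projective, duality and \cite{Le} identify the morphisms of $\MGL$-modules $M(X)\to M(V)\wedge T^j$ with the elements of $\Omega_{\dim X-j}(X\times V)$.

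A \emph{finite correspondence} is a diagram $X\leftarrow Z\to V$ in which $Z\to X$ is a finite flat local complete intersection morphism. For fixed $V$ and variable smooth $X$, these form a presheaf $\FC(V)$ of $E_\infty$-monoids under disjoint union. We use the following results of \cite{E1}; for the comparison with Gysin maps see also \cite{E2}.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} A finite correspondence induces a morphism $M(X)\to M(V)$, compatibly with sums, products and composition. For $X,Z,V$ smooth and projective, this morphism is the cobordism class $[Z\to X\times V]$.
\item\label{F2} The resulting map $\FC(V)\to\Omega_T^\infty M(V)$ is a group completion, up to motivic equivalence.
\end{enumerate}
\end{notation}

\begin{lemma}\label{finite}
If $X,V$ are smooth and projective, then every morphism $M(X)\to M(V)$ is a difference of two morphisms induced by finite correspondences.
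\end{lemma}

\begin{proof}
Let $\Phi$ be the class of such differences. We first show that
\begin{equation}\label{modL}
\Omega_{\dim X}(X\times V)\subseteq\Phi+\LB_{>0}\,\Omega_*(X\times V).
\end{equation}
By \cite[Theorem~1.6]{KV}, the Chow group in question is generated by classes $p_*(D_1\cdots D_r)$, where $P$ is smooth and projective, $p\colon P\to X\times V$ is flat, and the $D_i$ are divisors. The morphism $P\to X$ is flat of relative dimension $r$. By multilinearity we may assume that each $D_i$ is a sum of $\dim X+1$ very ample divisors. Containing a given subvariety of positive dimension then imposes more than $\dim X$ conditions on $|D_i|$. Hence general members of these systems, chosen successively, lower the dimension of every fiber at each step. Their intersection is smooth and finite over $X$, so it is a finite correspondence. This proves \eqref{modL}.

The summand $\MGL\wedge T^j$ of $M((\PB^1)^j)$ is the image of the projector $(\mathrm{id}-\infty)^{\otimes j}\in\Phi$. For $a\in\LB_j$, let $\hat a\colon M((\PB^1)^j)\to\MGL$ be the projection onto this summand followed by $a$. The elements with $\hat a\in\Phi$ form a graded subring $\LB'$ of $\LB$. We prove $\LB'_j=\LB_j$ by induction on $j\ge1$.

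By \eqref{modL}, there is a morphism $M((\PB^1)^j)\to M(\PB^j)$ in $\Phi$ whose restriction to the above summand is
\[
[\PB^j]+\sum_{i=1}^j b_i[\PB^{j-i}]\in\Omega_j(\PB^j),\qquad b_i\in\LB_i.
\]
Let $P$ be smooth and projective of dimension $j$, and let $p\colon P\to\PB^j$ be finite. Compose with the correspondence $\PB^j\leftarrow P\to\operatorname{Spec}\R$. Since decomposable elements of $\LB_j$ lie in $\LB'$ by induction, we get $[P]+b_j\deg p\in\LB'$. The self-maps of $\PB^j$ now give $(k^j-1)b_j\in\LB'$ for all $k\ge1$. No prime divides all the integers $k^j-1$, so $b_j\in\LB'$. Hence $[P]\in\LB'$, and $\LB'_j=\LB_j$.

Finally, let $a\in\LB_j$ and $y\in\Omega_{\dim X-j}(X\times V)$. Regard $y$ as a morphism into $M(V\times(\PB^1)^j)$. Then $ay=(\mathrm{id}\otimes\hat a)\circ y$. Applying \eqref{modL} to $y$, we obtain $ay\in\Phi+\LB_{>j}\,\Omega_*(X\times V)$. The lemma follows by iteration, since $\Omega_*$ vanishes in negative degrees.
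\end{proof}

Let $H_{d,N}$ be the open subscheme of the Hilbert scheme of $\AB^N\times V$ parametrizing the local complete intersections of length $d$ that project isomorphically onto subschemes of $\AB^N$. It is smooth, and the reduced subschemes form a dense open subset. Put $\MC_d=\operatorname{colim}_N H_{d,N}(\R)$.

\begin{lemma}\label{gp}
For $V$ smooth and projective, realization induces a group completion
\[
\coprod_{d\ge0}\MC_d\to\Omega^\infty(\Rea M(V))^{C_2}.
\]
\end{lemma}

\begin{proof}
The assignment $U\mapsto U(\R)$ extends to colimit preserving functors, both denoted by $r$, on motivic spaces and on motivic $S^1$-spectra. The first preserves finite products. Let $\omega E$ be the $S^1$-spectrum underlying a motivic spectrum $E$. The inclusions $U(\R)\subset U(\CB)$ induce a natural map
\[
c_E\colon r(\omega E)\to(\Rea E)^{C_2},
\]
and both sides preserve colimits in $E$. Forgetting the embedding in $\AB^\infty$ is a motivic equivalence, by the algebraic Whitney embedding theorem of \cite{E1}. Thus $r\FC(V)=\coprod\MC_d$. In view of \ref{F2}, we have to show that $c_{M(V)}$ is an equivalence.

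Consider first $E=H\Z\wedge W_+$, with $W$ smooth and projective. By \cite{RO}, Voevodsky's cancellation theorem and \cite[Theorem~6.8]{SV}, $\omega E$ is the motivic group completion of the presheaf $\coprod\Sym^dW$ on smooth schemes. For a possibly singular projective variety $Z$, the map $r(Z)\to Z(\R)$ is a stable equivalence. Indeed, take a proper cdh hypercover $Z_\bullet\to Z$ by smooth varieties. It induces an equivalence of motivic $S^1$-spectra \cite{Vo}, and $Z_\bullet(\R)\to Z(\R)$ is a proper hypercover. Hence $r(\omega E)$ is the group completion of $\coprod(\Sym^dW(\CB))^{C_2}$. The equivalence $\Rea H\Z\simeq H\underline\Z$ of \cite[Theorem~4.17]{HO} is defined by taking complex points of symmetric powers. It therefore identifies $c_E$ with the equivariant Dold--Thom equivalence \cite{dS}. Taking $W=V\times(\PB^1)^j$, we see that $c_E$ is an equivalence for $E=H\Z\wedge V_+\wedge T^j$, $j\ge0$.

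Now let $C^j$ be the cofiber of $c_E$ for $E=M(V)\wedge T^j$. The source and the target of this map are $j$-connective, the source by \cite{Mo}. Hence so is $C^j$. By the Hopkins--Morel--Hoyois theorem \cite{Ho}, $H\Z$ is the quotient of $\MGL$ by polynomial generators of $\LB$. It is thus obtained from $\MGL$ by attaching cells $\Sigma^k\MGL\wedge T^i$ with $k,i\ge1$. By the previous paragraph, $\Sigma C^j$ is built from spectra $\Sigma^kC^{j+i}$ with $k,i\ge1$. Consequently, if every $C^j$ is $(j+m)$-connective, then every $C^j$ is $(j+m+1)$-connective. It follows that $C^0=0$.
\end{proof}

The next lemma allows us to pass from correspondences back to maps.

\begin{lemma}\label{retract}
Let $V$ be a smooth projective rational variety. There is a point $v_0\in V(\R)$ with the following property. For each $d\ge1$, some rational map $\mu\colon\Sym^dV\dashrightarrow V$ is regular at $v+(d-1)v_0$, with value $v$, for all $v\in V(\R)$.
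\end{lemma}

\begin{proof}
Choose an affine open set $V'\supset V(\R)$, a function $\delta\in\mathcal O(V')$, and an isomorphism $\varphi$ of $V'_\delta=\{\delta\ne0\}$ onto a principal open subset of $\AB^w$. Choose $v_0\in V'_\delta(\R)$. We may assume that $\varphi(v_0)=0$ and $\delta(v_0)=1$.

For $k$ large, the rational map
\[
\nu(v,\varepsilon)=\varphi^{-1}\bigl(\varphi(v)+\delta(v)^k\varepsilon\bigr)
\]
is regular along $V'\times\{0\}\subset V'\times\AB^w$, and $\nu(v,0)=v$. To see this, write a generator $g$ of $\mathcal O(V')$ as $P(\varphi)/R(\varphi)$, with $R(\varphi)$ invertible on $V'_\delta$. For $k$ large, $P(\varphi+\delta^k\varepsilon)/R(\varphi)$ and $R(\varphi+\delta^k\varepsilon)/R(\varphi)$ belong to $\mathcal O(V')[\varepsilon]$, and their constant terms are $g$ and $1$.

Take $m\ge k$ such that $\delta^{m-k}\varphi$ is regular on $V'$. On $(V')^d$, write $\delta_i=\delta(v_i)$, $\varphi_i=\varphi(v_i)$, and put
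\[
\Psi=\frac{\sum_i\delta_i^{-m}\varphi_i}{\sum_i\delta_i^{-m}-(d-1)},\qquad
\alpha=\sum_{i>1}\delta_i^{-m}\varphi_i,\qquad
\beta=\sum_{i>1}\delta_i^{-m}-(d-1).
\]
Then $\Psi=\varphi_1+\delta_1^k\varepsilon$, where
$\varepsilon=\delta_1^{m-k}(\alpha-\beta\varphi_1)/(1+\delta_1^m\beta)$
is regular and vanishes along $V'\times\{v_0\}^{d-1}$. The symmetric rational map $\varphi^{-1}\circ\Psi=\nu(v_1,\varepsilon)$ descends to the required $\mu$.
\end{proof}

Give $\SB^n$ the trivial $C_2$-action. A continuous map $f\colon\SB^n\to V(\R)$ has a class
\[
[f]\in[\SB^n_+,\Rea M(V)]^{C_2}=\MR^{(\dim V)\rho}(\SB^n\times V(\CB)),
\]
which corresponds to the Gysin class of its graph. We call $[f]$ \emph{algebraic} if it is the restriction of the realization of an element of $\Omega_n(Q\times V)$.

\begin{theorem}\label{crit}
Let $V$ be a smooth projective rational variety with $V(\R)$ connected, and let $f\colon\SB^n\to V(\R)$ be continuous. If $[f]$ is algebraic, then $f$ is a uniform limit of regular maps.
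\end{theorem}

\begin{proof}
Let $v_0$ be as in Lemma~\ref{retract}, and let $\MC_\infty$ be the telescope of the maps $\MC_d\to\MC_{d+1}$ that add a point lying over $v_0$. Each $\MC_d$ is connected: the points of a reduced subscheme can be moved over $v_0$, and the family $z^2=s$ joins a conjugate pair to two real points.

The cyclic permutation of three points over $v_0$ is trivial in $\pi_1(\MC_3)$. Indeed, the nonzero real binary cubic forms parametrize a family of subschemes of $\PB^1$ of length $3$. The real parts of $e^{is}(z_1+iz_2)^3$, $0\le s\le2\pi$, form a loop of cubics with three distinct real roots, which are permuted cyclically. This loop is contractible in $\R^4\setminus\{0\}$. By \cite[Proposition~5.1]{BEH}, it follows that $\Z\times\MC_\infty$ is the group completion of $\coprod\MC_d$. Lemma~\ref{gp} now gives
\[
[\SB^n_+,\Rea M(V)]^{C_2}=\Z\oplus\pi_n(\MC_\infty).
\]

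A finite correspondence from $Q$ to $V$ can be embedded in some $\AB^N$ over the affine part of $Q$. It thus defines a regular map $\SB^n\to H_{d,N}(\R)$. The elements of $\pi_n(\MC_\infty)$ so obtained form a subgroup, since disjoint union gives sums and composition with a reflection of $\SB^n$ gives inverses. By Lemma~\ref{finite}, this subgroup contains the component of $[f]$. Hence, for $d$ and $N$ large and distinct points $p_i\in\R^N$, the map
\[
f_d\colon\SB^n\to H_{d,N}(\R),\qquad x\mapsto\{(p_1,f(x)),(p_2,v_0),\dots,(p_d,v_0)\}
\]
is homotopic to a regular map.

The smooth variety $H_{d,N}$ is birational to $\Sym^d(\AB^N\times V)$, so it is rational \cite{Ma}. Nonsingular rational real algebraic varieties are uniformly retract rational \cite{Ba3}. A continuous map into such a variety that is homotopic to a regular map is a limit of regular maps \cite{Ba2}. Thus $f_d$ is a uniform limit of regular maps. We compose these with the Hilbert--Chow morphism to $\Sym^dV$ and then with $\mu$. From some point on, the composites are regular, and they converge to $f$.
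\end{proof}

\section{Sphere bundles over unit spheres}\label{s3}

Let $U$ be a smooth variety. By a \emph{motive over $U$} we mean a direct summand of a sum of Tate twists of smooth projective $U$-schemes, the morphisms being the correspondences in $\Omega^*(X\times_UX')$.

\begin{lemma}\label{local}
If two motives $N,N'$ over $U$ are Zariski locally isomorphic, then $N$ is a direct summand of a finite sum of copies of $N'$.
\end{lemma}

\begin{proof}
Choose isomorphisms over the members $U_i$ of a finite open cover. Restriction to an open subset is surjective on $\Omega^*$. So these isomorphisms and their inverses extend to morphisms $\alpha_i\colon N\to N'$ and $\beta_i\colon N'\to N$ over $U$. The class $1-\beta_i\alpha_i$ is supported over $U\setminus U_i$, and therefore $\prod_i(1-\beta_i\alpha_i)=0$. Expanding, we get $1=\sum\beta_i\alpha_i'$ for some $\alpha_i'\colon N\to N'$.
\end{proof}

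\begin{proposition}\label{quadric}
For every smooth projective quadric $W$ over $\R$ and every $k$, the map
\[
\Omega^k(Q\times W)\to\MR^{k\rho}(\SB^n\times W(\CB))
\]
is surjective.
\end{proposition}

\begin{proof}
Call a motive $N$ over $\R$ \emph{good} if, for all $k$, the map $\Omega^k(N)\to\MR^{k\rho}(N)$ is surjective and $\MR^{k\rho+1}(N)=0$. It suffices to prove that products of two quadrics are good. Indeed, let $Q'\subset Q$ be the quadric at infinity. The space $(Q\setminus Q')(\CB)$ equivariantly deformation retracts onto $\SB^n$, so there is an exact Gysin sequence
\[
\MR^{k\rho}(Q\times W)\to\MR^{k\rho}(\SB^n\times W(\CB))\to\MR^{(k-1)\rho+1}(Q'\times W).
\]

In $\MR$-cohomology, restriction to complex cobordism followed by the transfer is multiplication by $2$. Over $\CB$, a product of quadrics is cellular. The assertion therefore holds after inverting $2$. In the rest of the proof we localize at $2$.

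Let $P_j$ be the quadric defined by the sum of $2^j+1$ squares. Let $R_j$ be its Rost motive, the summand that over $\CB$ consists of the Tate motives of dimensions $0$ and $2^j-1$. In particular, $R_0=\operatorname{Spec}\CB$. Real quadrics are excellent, so their motives are sums of twists of the point and of the $R_j$ \cite{Ro,KM}. These decompositions lift from Chow groups to $\Omega$ \cite[Section~2]{VY}. If $i\ge j$, then $R_i$ splits over a dense open subset of $P_j$, and the translates of this subset under the orthogonal group cover $P_j$. By Lemma~\ref{local}, $R_i\otimes R_j$ is a summand of a sum of twists of the motive of $P_j$. The point is good \cite{HK1}, and so is $R_0$. It remains to treat $R_j$ for $j\ge1$.

Put $m=2^{j+1}-2$. The $m$-manifold $P_j(\CB)$ has a free involution, so it maps equivariantly to the sphere $S^m$ with the antipodal action. Its quotient is the Grassmannian of planes in $\R^{2^j+1}$. The characteristic number $w_1^m$ of the tautological bundle is the parity of the Catalan number of index $2^j-1$, which is odd. Hence the map has odd degree. The induced map $\Rea R_j\to\MR\wedge S^m_+$ is then an underlying equivalence of free $C_2$-spectra, and so an equivalence.

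Let $B_d$ be the sum over $k$ of the coefficient groups of the Borel completion of $\MR$ in degrees $k\rho+d$. By \cite{HK1}, see also \cite[Appendix~A]{GM}, $B_*$ is the $\LB$-subalgebra of
\[
\LB[a,u^{\pm1}]/(v_ia^{2^{i+1}-1}:i\ge0),\qquad v_0=2,
\]
generated by $a$ and the elements $v_iu^{2^il}$, $l\in\Z$. Here $\LB$, $a$, $u$ have degrees $d=0,1,4$, and restriction to complex cobordism sets $a=0$, $u=1$. Thus $B_*$ is spanned over $\LB$ by the powers of $a$ and the elements
\[
a^sv_iu^{2^il},\qquad 0\le s\le2^{i+1}-2,\qquad\text{of degree }s+2^{i+2}l.
\]
Comparing residues modulo $2^{i+2}$, we find
\[
B_{-1}=B_{-1-2^{j+1}}=0,\qquad B_0=\LB,\qquad B_{-2^{j+1}}=I_j\,u^{-2^{j-1}},
\]
where $I_j=(v_0,\dots,v_{j-1})$. The cofiber sequence of $S^m_+\to S^0$ gives exact sequences
\[
B_d\to\MR^{*\rho-d}(S^m)\to B_{d-2^{j+1}}.
\]
For $d=-1$ we get $\MR^{*\rho+1}(R_j)=0$. For $d=0$ we see that $\MR^{*\rho}(R_j)$ injects into the complex cobordism $\LB\cdot1\oplus\LB\cdot[\mathrm{pt}]$ of $R_j$, with image contained in $\LB\cdot1\oplus I_j\cdot[\mathrm{pt}]$. By the theorem of Vishik and Yagita \cite[Theorem~3.5]{VY}, this last subgroup is the image of $\Omega^*(R_j)$. Hence $R_j$ is good.
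\end{proof}

\begin{notation}\label{not3}
Let $A$ be the ring of regular functions on $\SB^n$ and $F$ its field of fractions. The coordinate ring of $\SB^n$ is factorial for $n\ge2$, and so is its localization $A$. A compact Lie group $K$ is regarded as an algebraic group over $\R$ in the usual way. All continuous representations of $K$ are then algebraic.

By a \emph{$K$-torsor} we mean a torsor $E$ over $\operatorname{Spec}A$ that has a real point. As $\SB^n$ is connected, $E(\R)\to\SB^n$ is then a principal bundle. For $K$ connected, its clutching class in $\pi_{n-1}(K)$ is called the \emph{class} of $E$. We say that $E$ is \emph{locally trivial} if it is so in the Zariski topology. By \cite{CO}, this holds if and only if the generic fiber $E_F$ is trivial. Pulling back by a regular map $\psi\colon\SB^n\to\SB^n$ preserves local triviality and multiplies the class by $\deg\psi$.
\end{notation}

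Everything that we need from Sections \ref{s2} and \ref{s3} is contained in the next statement. The approximating maps in it are not required to be sections.

\begin{theorem}\label{bundle}
Let $E$ be a locally trivial $K$-torsor, and let $K$ act orthogonally on $\R^{w+1}$, $w\ge1$. Then every continuous section $f$ of the sphere bundle $\Sigma=E(\R)\times^K\SB^w$ is a uniform limit of regular maps $\SB^n\to\Sigma$.
\end{theorem}

\begin{proof}
The torsor is defined and locally trivial over an open set $U\subset Q$ containing $\SB^n$. Let $W$ be the projective closure of $\SB^w$, and put $\WC=E\times^KW$. Choose a smooth projective variety $V$ over $Q$ whose restriction to $U$ is $\WC$. Then $V$ is rational and $V(\R)=\Sigma$.

The graph of $f$ lies in $\WC(\CB)|_{\SB^n}\subset\SB^n\times V(\CB)$. Hence $[f]$ is the Gysin image of a class $\gamma\in\MR^{w\rho}(\WC(\CB)|_{\SB^n})$. Correspondences over $U$ act on such groups, compatibly with realization. By Lemma~\ref{local}, the motive of $\WC$ over $U$ is a summand of a sum of copies of that of $U\times W$. Proposition~\ref{quadric} therefore shows that $\gamma$ comes from $\Omega^w(\WC)$. We push the latter class forward to $U\times V$ and extend it to $Q\times V$. Thus $[f]$ is algebraic, and Theorem~\ref{crit} applies.
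\end{proof}

\section{Regular maps into locally trivial torsors}\label{s4}

Let $\theta\in K$ satisfy $\theta^2=1$, and let $c$ be an invertible function. We write $\theta(c)$ for the torsor induced from the double cover $s^2=c$ by the homomorphism $-1\mapsto\theta$. If $\theta$ is central, any $K$-torsor can be twisted by $\theta(c)$. Twisting by a positive unit of $A$ does not change the class.

Let $D(k)\subset F^*$ be the set of nonzero sums of $k$ squares. We collect some standard facts about quadratic forms, for which we refer to \cite{Lam,KMRT}.
\begin{enumerate}[label=(Q\arabic*)]
\item\label{Q1} (Pfister) The set $D(2^r)$ is a group, and it consists of the similarity factors of the sum of $2^r$ squares.
\item\label{Q2} (Jacobson) A torsor over $F$ under $\ON(m)$, $\SO(m)$, $\U(m)$, $\SU(m)$, $\Sp(m)$ or $G_2$ is trivial if and only if the quadratic form obtained by twisting the standard real representation is a sum of squares.
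\item\label{Q3} Let $2^{r-1}<m\le2^r$. The group of spinor norms of the sum of $m$ squares is $D(2^r)$. Thus the $\Spin(m)$-torsors over $F$ that induce the trivial $\SO(m)$-torsor are the $(-1)(c)$, and $c$ is determined exactly modulo $D(2^r)$.
\end{enumerate}

\begin{lemma}\label{reduce}
Let $(K,K')$ be one of the pairs
\begin{gather*}
(\SO(m+1),\SO(m)),\quad(\SU(m+1),\SU(m)),\quad(\Sp(m),\Sp(m-1))\qquad(m\ge1),\\
(G_2,\SU(3)),\qquad(\Spin(7),G_2),\qquad(\Spin(m+1),\Spin(m))\quad(9\le m\le15).
\end{gather*}
Let $E$ be a locally trivial $K$-torsor, and let $P\subset E(\R)$ be a continuous reduction to $K'$. Then there exist a locally trivial $K'$-torsor $E'$, an isomorphism of topological bundles $E'(\R)\cong P$, and a regular map $E'(\R)\to E(\R)$ homotopic to the inclusion of $P$.
\end{lemma}

\begin{proof}
In each case $K/K'$ is the unit sphere of a representation of $K$. By Theorem~\ref{bundle}, the section of $E(\R)/K'$ defined by $P$ is homotopic to a regular map $g$. Let $\psi\colon\SB^n\to\SB^n$ be the projection of $g$, and let $E'$ be the pullback of $E\to E/K'$ by $g$. The covering homotopy theorem gives all the assertions except local triviality. The $K$-torsor induced by $E'$ is $\psi^*E$, which is trivial over $F$. By Witt cancellation, \ref{Q2} and \ref{Q3}, the torsor $E'_F$ is trivial as well.
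\end{proof}

A simply connected compact group of classical type is a product of groups $\SU(m)$, $\Sp(m)$, $G_2$ and $\Spin(m)$, the last with $m\ge7$.

\begin{proposition}\label{sections}
Let $K$ be either $\SO(m)$ or a simply connected compact group of classical type, and let $E$ be a locally trivial $K$-torsor. Then every continuous section $f$ of $E(\R)$ is homotopic to a regular map $\SB^n\to E(\R)$.
\end{proposition}

\begin{proof}
A section is a reduction to the trivial group. For $\SO(m)$, $\SU(m)$, $\Sp(m)$ and $G_2$, we apply Lemma~\ref{reduce} repeatedly.

Let $K=\Spin(m)$, where $m\ge7$ and $2^{r-1}<m\le2^r$. The image of $f$ in $\bar E=E/\{\pm1\}$ is homotopic to a regular map $g$. Since $A$ is factorial, the pullback of $E\to\bar E$ by $g$ is a double cover $s^2=c$, with $c$ a positive unit of $A$. As $E$ is locally trivial, \ref{Q3} gives $c\in D(2^r)$. By \ref{Q1}, Theorem~\ref{bundle} applies to the bundle
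\[
\{(x,u_1,u_2)\in\SB^n\times\R^{2^{r-1}}\times\R^{2^{r-1}}:|u_1|^2+|u_2|^2=c(x)\}.
\]
Approximate the section $u_1=u_2=\sqrt{c/2}\,e_1$. This gives a regular map $\psi_1\colon\SB^n\to\SB^n$ of degree $1$ and null homotopic regular maps $u_1,u_2\colon\SB^n\to\R^{2^{r-1}}\setminus\{0\}$ with $c\circ\psi_1=|u_1|^2+|u_2|^2$.

The unit $c'=|u_2|^2/|u_1|^2$ lies in $D(2^{r-1})$. In the same way we obtain $c'\circ\psi_2=|u_3|^2$, with $\psi_2$ regular of degree $1$ and $u_3\colon\SB^n\to\R^{2^{r-1}}$ regular. The maps $v=u_1\circ\psi_2$ and $v'=(1,u_3)$ can be regarded as null homotopic regular maps into $\R^m\setminus\{0\}$, and
\[
c\circ\psi_1\circ\psi_2=|v|^2|v'|^2.
\]
Multiply $g\circ\psi_1\circ\psi_2$ by the product of the reflections along $v$ and $v'$. The resulting regular map is homotopic to $g$, and it pulls back $E\to\bar E$ to a trivial cover. One of its two regular lifts is homotopic to $f$.

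Finally, let $K=K_1\times K_2$. By induction on the number of factors, the image of $f$ in $E(\R)/K_2$ is homotopic to a regular map $g$. We lift the homotopy and apply the induction hypothesis to the pullback of $E\to E/K_2$ by $g$, which is a locally trivial $K_2$-torsor.
\end{proof}

\section{Torsors with a prescribed class}\label{s5}

Write a point of $\SB^n$ as $(x_0,x')$, with $x'\in\R^n$, and put $t=1-x_0$. Since $2t=t^2+|x'|^2$, we have $t\in D(n+1)$.

\begin{lemma}\label{clutch}
Let $L$ be a compact group, let $\theta\in L$ satisfy $\theta^2=1$, and let $h\colon\SB^{n-1}\to L$ be a polynomial map with $h(-y)=\theta h(y)=h(y)\theta$. Then there is an $L$-torsor $E$ with clutching function $h$ and $E_F=\theta(t)$.

Suppose moreover that $n$ is a power of $2$, and that $V$ is a real representation of $L$ whose associated vector bundle has $w_n=0$. Then the dimension $d$ of the $(-1)$-eigenspace of $\theta$ in $V$ is divisible by $2n$.
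\end{lemma}

\begin{proof}
Over $\{1\mp x_0\ne0\}$ take the torsor $\theta(1\mp x_0)$. It consists of the pairs $(s_\pm,l)$ with $s_\pm^2=1\mp x_0$, modulo $(s_\pm,l)\sim(-s_\pm,\theta l)$. We glue these two torsors by the well-defined isomorphism
\[
(s_+,l)\mapsto\bigl(s_-,\,h(x'/(s_+s_-))\,l\bigr).
\]
Choosing positive square roots shows that the clutching function is $h$.

View $\PB^n(\R)$ as an $n$-disc with antipodal boundary points identified, and map it to $\SB^n$ by collapsing the boundary. Since $h(-y)^{-1}h(y)=\theta$, the pullback of $E(\R)$ is induced from the universal cover through $\theta$. Hence $(1+z)^d=1$ in $H^*(\PB^n(\R);\Z/2)=(\Z/2)[z]/(z^{n+1})$. As $n$ is a power of $2$, this means that $2n$ divides $d$.
\end{proof}

Let $a(k)$ be the least $d$ for which there is a linear map $\SB^{k-1}\to\ON(d)$. By the Hurwitz--Radon theorem, $a(k)$ divides every $d$ with this property. Its values for $k=1,\dots,8$ are $1,2,4,4,8,8,8,8$, and $a(k+8)=16a(k)$. In particular, $a(k)>k$ unless $k=1,2,4,8$.

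\begin{proposition}\label{realize}
Let $n\ge3$, $n\ne4$, and let $\beta\in\pi_{n-1}(L)$.
\begin{enumerate}[label=\normalfont(\roman*)]
\item If $L$ is $\SU(m)$ or $\Sp(m)$, or if $L=\SO(m)$ and $n\ne8$, then $\beta$ is the class of a locally trivial torsor.
\item If $L=\Spin(m)$, $m\ge7$ and $n\ne8$, then $\beta$ is the class of a torsor $E$ satisfying one of the following conditions: either $E$ is locally trivial, or
\[
E_F=(-1)(t),\qquad n\text{ is a power of }2,\qquad n/2<m\le n,\qquad m\ge10.
\]
\item If $L=G_2$, then $\beta$ is the class of a locally trivial torsor.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Each stable group $\pi_{n-1}(\ON)$, $\pi_{n-1}(\U)$, $\pi_{n-1}(\Sp)$ is generated by linear maps $h$ coming from Clifford modules \cite{ABS,Ka}. The real dimension of such a module is divisible by $a(n)$. For $n=8$ it is divisible by $16$ in the complex and quaternionic cases. Under our assumptions it is therefore divisible by a power of $2$ greater than $n$. Apply Lemma~\ref{clutch} with $\theta=-1$. By \ref{Q1} and \ref{Q2}, the resulting torsor is locally trivial.

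Take direct sums and pullbacks by a reflection, and in the real and complex cases add the inverse of the determinant. In this way the stabilization of $\beta$ is realized by a locally trivial torsor under $\SO(N)$, $\SU(N)$ or $\Sp(N)$, with $N$ large. This torsor has a continuous reduction to $L$ of class $\beta$. Repeated use of Lemma~\ref{reduce} proves (i).

(ii) By (i), there is a locally trivial $\SO(m)$-torsor of class $\beta$. The obstruction to lifting it to $\Spin(m)$ lies in $H^2(A,\mu_2)$. This group injects into the Brauer group of $F$, because $A$ is regular and factorial. So a lift $E$ exists. By \ref{Q3}, $E_F=(-1)(c)$ for some $c\in F^*$. Let $2^{r-1}<m\le2^r$.

Suppose that $c$ has odd order at a prime element $q$ of $A$. The $\SO(m)$-torsor is trivial over $A_{(q)}$, so $c\in A_{(q)}^*D(2^r)$. Thus some sum of $2^r$ squares has odd order at $q$. It follows that
\begin{equation}\label{iso}
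\text{the sum of $2^r$ squares is isotropic over the residue field of $q$.}
\end{equation}

In the stereographic coordinates $y=x'/t$ we have $F=\R(y)$ and $1+|y|^2=2/t$. Modulo squares, $c$ is a product of a sign, a power of $t$, and distinct irreducible polynomials $p\in\R[y]$ prime to $1+|y|^2$. Up to a power of $t$, each such $p$ is either a unit of $A$ or a prime element $q$ of $A$. In the second case \eqref{iso} holds. Knebusch's norm theorem \cite{Kn} states that if a Pfister form over $\R$ is isotropic over the function field of $p=0$, then $p$ or $-p$ is a similarity factor of it. Hence $\pm p\in D(2^r)$. Consequently $c\in A^*t^\varepsilon D(2^r)$, with $\varepsilon\in\{0,1\}$. After twisting by a unit, we may assume that $c=t^\varepsilon$. The lift then has real points, and its class is $\beta$.

If $\varepsilon=1$, apply \eqref{iso} to $q=t$. The residue field is the function field of the cone $|x'|^2=0$, so $n\le2^r$ by the Cassels--Pfister subform theorem. If $n<2^r$, then $t\in D(2^r)$. Thus $E$ is locally trivial unless $\varepsilon=1$ and $n=2^r$. This proves (ii), except for $(n,m)=(16,9)$.

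In that case, let $V$ and $\Delta$ be the vector and spinor bundles associated with $\beta$. Modulo decomposable classes, the components in $H^{16}$ of their Chern characters are $2\sum z_i^8/8!$ and $-17\sum z_i^8/8!$, where $\pm z_i$ are the nonzero Chern roots of $V\otimes\CB$. Hence $2[\Delta]=-17[V]$ in $\widetilde{KO}(\SB^{16})=\Z$, and $[V]$ is even. The stable class and the Euler number identify $\pi_{15}(\Spin(16))$ with $\Z\oplus2\Z$. The image of $\beta$ in this group has Euler number zero, so it equals $2\beta'$ for some $\beta'$.

Realize $\beta'$ by a $\Spin(16)$-torsor with generic fiber $(-1)(t^\varepsilon)$. The regular map
\[
\psi(x_0,x_1,x'')=\frac{(2x_0,\ x_1^2-|x''|^2,\ 2x_1x'')}{1+x_0^2}
\]
of $\SB^{16}$ to itself has degree $2$, and $t\circ\psi=t^2/(1+x_0^2)$. Pull back by $\psi$ and twist by $(-1)(1+x_0^2)$. We obtain a locally trivial torsor of class $2\beta'$. Lemma~\ref{reduce} turns it into a locally trivial $\Spin(9)$-torsor of class $\beta$.

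(iii) Since $\pi_7(G_2)=0$, we may assume that $n\ne8$. We apply (ii) to $\Spin(7)$, and then Lemma~\ref{reduce}.
\end{proof}

When $n$ is a power of $2$, the torsors at our disposal need not be locally trivial. The following lemma tells us when they become so after extension of the structure group.

\begin{lemma}\label{inv}
Let $n$ be a power of $2$, and let $K$ be a simply connected simple compact group of classical type. Let $\theta\in K$ satisfy $\theta^2=1$. Assume that in every real representation of $K$ the dimension of the $(-1)$-eigenspace of $\theta$ is divisible by $2n$. Then $\theta(t)$ is trivial over $F$, except possibly when $n\ge16$, $K=\Spin(m)$, $m\le n$ and $\theta=-1$.
\end{lemma}

\begin{proof}
We have $t\in D(2n)$. So \ref{Q1} and \ref{Q2} settle the groups $\SU(m)$, $\Sp(m)$ and $G_2$.

Let $K=\Spin(m)$ with $m\ge7$, and let $d$ be the dimension of the $(-1)$-eigenspace of $\theta$ in $\R^m$. Since $4$ divides $d$, the image of $\theta$ in $\SO(m)$ is the element $-I$ of a subgroup $\SU(d/2)$. This subgroup lifts to $K$. Hence $\theta=\pm\theta'$, where $\theta'(t)$ is trivial by \ref{Q1} and \ref{Q2} applied to $\SU(d/2)$. If $\theta=-\theta'$, then $\theta(t)\cong(-1)(t)$, which is trivial for $m>n$ by \ref{Q3}. If $\theta=-\theta'$ and $m\le n$, then $d=0$, $\theta=-1$ and $n\ge8$. The value $n=8$ is ruled out by the spin representations of dimension $8$.
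\end{proof}

\begin{theorem}\label{torsor}
Let $\iota\colon L\to K$ be a homomorphism of compact groups, with $K$ simply connected and of classical type. Assume that $L$ is simply connected and of classical type if $n\ge3$, and that $L=\U(1)$ if $n=2$. Then every $\beta\in\pi_{n-1}(L)$ with $\iota_*\beta=0$ is the class of an $L$-torsor $E$ for which $E\times^LK$ is locally trivial.
\end{theorem}

\begin{proof}
If $n$ is not a power of $2$, we apply Proposition~\ref{realize} to each simple factor of $L$. Two cases remain.

\begin{case}
Let $n=2,4$ or $8$. We claim that $\beta=[h]+\beta'$, where $h$ is as in Lemma~\ref{clutch} and the term $\beta'$ occurs only for $n=8$.

For $n=2$, take $h(y)=y^k$. For $n=4$, the group $\pi_3$ of each simple factor is generated by a homomorphism $\SB^3\to L$. We take for the components of $h$ pointwise powers of these homomorphisms.

For $n=8$, write $L=L_0\times L'$, where $L_0$ is the product of the factors $\Spin(m)$, $m\ge7$. Let $\beta'$ be the component of $\beta$ in $L'$. Left and right multiplication by unit octonions generate $\pi_7(\SO(8))$, and this group maps onto $\pi_7(\SO(m))$ for $m\ge9$. Conjugation by unit octonions generates $\pi_7(\SO(7))$ \cite{TSY}. So each component of $\beta$ in $L_0$ comes from an even or odd polynomial map into $\SO(7)$ or $\SO(8)$ that sends $1$ to $1$. The complex affine quadric of dimension $7$ is simply connected. Hence this map lifts to a polynomial map $h$ into the spin group, and $h(-y)h(y)^{-1}$ is a constant central element. This proves the claim.

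For $n=8$, Proposition~\ref{realize} realizes $\beta'$ by a locally trivial $L'$-torsor. Every vector bundle associated with $\beta'$ has $w_8=0$. Indeed, $\pi_7(G_2)=0$, the cohomology rings of $B\SU(m)$ and $B\Sp(m)$ are generated by Chern classes, and $c_4$ is divisible by $6$ on $\SB^8$.

Let $E$ be the torsor of Lemma~\ref{clutch}; for $n=8$, take its product with the $L'$-torsor just obtained. It has class $\beta$ and generic fiber $\theta(t)$. Since $\iota_*\beta=0$, every representation of $K$ gives a bundle with $w_n=0$ when associated with $h$. By Lemmas \ref{clutch} and \ref{inv}, the torsor induced from $\theta(t)$ is trivial in each simple factor of $K$.
\end{case}

\begin{case}
Let $n\ge16$ be a power of $2$. Proposition~\ref{realize} gives a torsor $E$ of class $\beta$ with $E_F=\theta(t)$. Here $\theta$ is the product of the elements $-1$ of certain factors $\Spin(m_i)$ of $L$, with $n/2<m_i\le n$ and $m_i\ge10$. These inequalities imply that $2n$ divides $a(m_i)$.

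A real representation of $\Spin(m_i)$ on which $-1$ acts as $-I$ carries the $m_i-1$ anticommuting complex structures $e_1e_k$. Its dimension is thus divisible by $a(m_i)$. Decomposing under the center of $L$, we see that the $(-1)$-eigenspace of $\theta$ in any real representation of $L$ has dimension divisible by $2n$. By Lemma~\ref{inv}, we are done unless $\theta$ maps to $-1$ in a factor $\Spin(m)$ of $K$ with $m\le n$.

Suppose that it does, and let $E_1$ be the induced $\Spin(m)$-torsor. The $\SO(m)$-torsor $E_1/\{\pm1\}$ is locally trivial, and it has a continuous section because $\iota_*\beta=0$. By Proposition~\ref{sections}, it becomes trivial after pullback by a regular map $\psi$ of degree $1$. Therefore $\psi^*E_1\cong(-1)(u)$ for a positive unit $u$ of $A$. Comparing generic fibers and using \ref{Q3}, we get
\[
u\cdot(t\circ\psi)\in D(n).
\]
But $D(n)$ is the group of spinor norms for each of the factors $\Spin(m_i)$. Hence the twist of $\psi^*E$ by $\theta(u)$ is itself locally trivial. Its class is $\beta$.\qedhere
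\end{case}
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s6}

The case $n=1$ is contained in \cite[Theorem~A]{BW}, so let $n\ge2$. By \cite[Theorem~1.1]{BK}, it is enough to show that a continuous map $f\colon\SB^n\to Y$ is homotopic to a regular one. Let $y_0$ be the point with isotropy group $H$. After translation by an element of $G$, the map $f$ represents a class $\alpha\in\pi_n(Y,y_0)$.

Choose a maximal compact subgroup of $H$ and a maximal compact subgroup of $G$ containing it. Let $H_c\subset G_c$ be their identity components. These groups have the same homotopy groups in positive degrees as $H$ and $G$. Let $K$ be the universal cover of the commutator subgroup of $G_c$.

If $n\ge3$, let $L$ be the universal cover of the commutator subgroup of $H_c$, and let $\iota\colon L\to K$ be the induced homomorphism. If $n=2$, then
\[
\pi_2(Y,y_0)=\operatorname{Ker}\bigl(\pi_1(H_c)\to\pi_1(G_c)\bigr).
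\]
In this case, represent $\alpha$ by a homomorphism $L=\U(1)\to H_c$. Being null homotopic in $G_c$, it lifts to a homomorphism $\iota\colon L\to K$.

In both cases $K$ acts regularly on $Y$, and $\iota(L)$ fixes $y_0$. The exact homotopy sequences show that $\alpha$ comes from the homotopy quotient of $K$ by $L$. In other words, there are a topological principal $L$-bundle $P$ over $\SB^n$ and a continuous section $s$ of $P\times^LK$ such that $f$ is homotopic to $\pi\circ s$, where
\[
\pi\colon P\times^LK\to Y,\qquad[p,k]\mapsto k^{-1}\cdot y_0.
\]
The class $\beta$ of $P$ satisfies $\iota_*\beta=0$. By Theorem~\ref{torsor}, we may take $P=E(\R)$, where $E$ is an $L$-torsor and $E\times^LK$ is locally trivial. The map $\pi$ is then regular, since it descends from the $L$-invariant regular map $k\mapsto k^{-1}\cdot y_0$. By Proposition~\ref{sections}, the section $s$ is homotopic to a regular map $g$. Thus $f$ is homotopic to the regular map $\pi\circ g$.\qed

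\end{document}
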